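\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\M{\mathcal{M}}
\def\O{\mathcal{O}}
\def\T{\mathcal{T}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\g{\mathfrak{g}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
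\title{Homogeneous Space Fibrations over Real Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a projective homogeneous variety over the function field of a real algebraic surface has a rational point. Apart from the existence of an algebraic universal torsor, the only obstruction is topological. The criterion applies to all groups and all parabolic subgroups, and allows arbitrary ramification. For a fibration that is smooth over a projective surface, a rational section exists exactly when some universal torsor has a continuous section over the real locus, away from finitely many points.
\end{abstract}
\maketitle

\section{Introduction}

A variety $X$ over a field $K$ is \emph{projective homogeneous} if it becomes a quotient $G/P$ by a parabolic subgroup over $\overline K$. Suppose that $K$ is the function field of a complex surface. Extending work of de Jong, He and Starr \cite{dJHS}, Zhu \cite{Zhu} proved that $X$ has a rational point as soon as it has a universal torsor, that is, as soon as the elementary obstruction of Colliot-Th\'el\`ene and Sansuc \cite{CTS} vanishes. What is the corresponding statement for a real surface?

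Three new obstacles appear. First, $X$ may have no point over some real closure of $K$. Second, there are obstructions at valuations: the form $\langle1,1\rangle\otimes\langle1,u,v,-uv\rangle$ over $\R(u,v)$ is anisotropic, although it is indefinite at every ordering and its quadric has a universal torsor. The third obstacle is global and was found by Benoist \cite{Benoist}. By Hodge theory, he proved that period equals index for Brauer classes on real surfaces which vanish at the real points. He also showed that the index of an unramified class depends on whether a certain mod $2$ cohomology class on the real locus is algebraic. These are results about twisted Grassmannians.

We show that a single topological condition accounts for all three obstacles, for every $G/P$. We begin with fibrations that have no degenerate fibers. By a \emph{homogeneous fibration} we mean a smooth projective morphism with projective homogeneous fibers.

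\begin{theorem}\label{smooth}
Let $\X\to S$ be a homogeneous fibration over a smooth projective connected surface over $\R$. It has a rational section if and only if there is a universal torsor $\T\to\X$ such that $\T(\R)\to S(\R)$ has a continuous section outside a finite set.
\end{theorem}

Equivalently, the finite covering of $S(\R)$ formed by the connected components of the fibers of $\T(\R)$ has a section. Here are two explicit cases.

\begin{cor}\label{quadric}
Let $V$ be a vector bundle of rank at least $5$ on $S$, with a nondegenerate quadratic form valued in a line bundle. Let $\Theta\subset S(\R)$ be the locus where the signature is Lorentzian, and let $w\in H^1(\Theta,\Z/2)$ classify the double cover given by the two halves of the light cone. The form is isotropic over $\R(S)$ if and only if it is indefinite at every real point and $w=w_1(N)|_\Theta$ for some $N\in\Pic(S)$.
\end{cor}

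\begin{cor}\label{quasisplit}
In Theorem \ref{smooth}, suppose that $\Aut^\circ(\X_b)$ is quasisplit for all $b\in S(\R)$. Then $\X\to S$ has a rational section if and only if the elementary obstruction of its generic fiber vanishes.
\end{cor}

For Grassmannians, Corollary \ref{quasisplit} gives the unramified case of Benoist's period-index theorem.

To treat arbitrary ramification we use finite groups. Let $\Gamma$ be a finite group acting faithfully on a smooth projective connected surface $S$ over $\R$. A $\Gamma$-equivariant homogeneous fibration $\X\to S$ defines by descent a projective homogeneous variety $X$ over $K=\R(S)^\Gamma$. Every projective homogeneous variety over the function field of a real surface arises in this way (Lemma \ref{allX}). The group $\Lambda=\Gamma\times\Gal(\C/\R)$ acts on $S(\C)$. Let $S^{\rm nf}\subset S(\C)$ be the set of points with nontrivial stabilizer. It has real dimension at most two, and equals $S(\R)$ when $\Gamma$ is trivial. Our main result is the following.

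\begin{theorem}\label{main}
The variety $X$ has a $K$-point if and only if, after replacing $S$ by a smooth equivariant blowup, there is a $\Gamma$-equivariant universal torsor $\T\to\X$ such that $\T(\C)\to S(\C)$ has a continuous $\Lambda$-equivariant section over $S^{\rm nf}$.
\end{theorem}

\begin{remark}
The proof depends on a recent preprint of Wu \cite{Wu}, whose main theorem is recalled as Theorem \ref{wu}. It establishes the tight approximation property of Benoist and Wittenberg \cite{BW} for rationally connected varieties over real curves, building on Du, Guo and Xie \cite{DGX}. Wu applies it to pencils on surfaces without real points. Real points are the main difficulty here. Our argument is analytic, and we claim nothing over other real closed fields or over bases of higher dimension.
\end{remark}

\subsection{Sketch of the proof of Theorem \ref{main}}

As in \cite{dJHS,Zhu}, a pencil identifies $K$ with the function field of a curve $C$ over $k=\R(t)$. The union of the complex curves lying over the circle $\P^1(\R)$ is a real hypersurface of $S(\C)$, which we call the \emph{wall}. Let $k'$ be the field of real meromorphic functions on this circle.

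\smallskip\noindent
\textbf{Step 1.} We extend the continuous section to the wall and make it meromorphic by gauge transformations. This gives a $k'(C)$-point of $\T$ whose divisor of poles is defined over $k$.

\smallskip\noindent
\textbf{Step 2.} We attach rational curves to this section. The resulting component of the space of sections is geometrically irreducible over $k$.

\smallskip\noindent
\textbf{Step 3.} We prove that this component is rationally connected. We need this for a prescribed divisor of poles and in the presence of bad fibers, so the theorem of \cite{Zhu} on generic fibers of the Abel map does not apply. We use instead the Lie brackets of linear families of sections.

\smallskip\noindent
\textbf{Step 4.} Wu's theorem turns the $k'$-point of this component into a $k$-point.

\smallskip
Section \ref{s:torsors} contains preliminaries. Step 1 is Section \ref{s:wall}, Step 2 occupies Sections \ref{s:combs} and \ref{s:connect}, and Step 3 is Section \ref{s:bracket}. The theorems and their corollaries are proved in Section \ref{s:proof}.

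\section{Universal Torsors and Equivariant Models}\label{s:torsors}

All fields have characteristic zero. We write $P'$ for the derived group of a group $P$.

Let $\X\to S$ be a homogeneous fibration over a smooth variety. By \cite{Dem}, $\Aut^\circ(\X/S)$ is an adjoint semisimple group scheme. Let $\G$ be its simply connected cover. The Picard group of a geometric fiber $G/P$ has a canonical basis of fundamental line bundles, dual to the classes of Schubert lines. These bases form a finite \'etale cover $S'\to S$. Put $Q=\Res_{S'/S}\mathbb G_m$.

A \emph{universal torsor} is a $Q$-torsor $\T\to\X$ which on every geometric fiber is $G/P'\to G/P$. It amounts to a line bundle on $\X\times_SS'$ which restricts to the fundamental line bundles. We regard $\T$ as the space of nonzero vectors in their duals. The action of $\G$ lifts uniquely to $\T$, transitively on geometric fibers. The morphism $\T\to S$ is quasi-affine. Over $\C$ the space $G/P'$ is $2$-connected, because $G$ and $P'$ are simply connected and $\pi_2(G)=0$.

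The spaces of genus zero stable maps to $G/P$ of a given class are smooth and irreducible \cite{KP}. Since $P$ is connected, the same is true when a marked point is required to map to a given point. Every nonzero class with nonnegative coordinates is represented by a union of lines through that point.

\begin{lemma}\label{allX}
Every projective homogeneous variety $X$ over the function field $K$ of a real surface comes from an equivariant homogeneous fibration as in Theorem \ref{main}.
\end{lemma}

\begin{proof}
The variety $X$ is a twist of a split flag variety $X_0$ over $\R$. By \cite{CGR}, the twisting torsor reduces to a finite $\R$-subgroup $A\subset\Aut(X_0)$. Choose a finite Galois extension $L/K$ which contains $\C$ and splits this $A$-torsor. Then $\Gamma=\Gal(L/K)$ acts semilinearly on $X_{0,\C}$ through a cocycle with values in $A(\C)$. Take an equivariant smooth projective model $S$ of $L$, and put $\X=X_{0,\C}\times_\C S$.
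\end{proof}

\section{Sections along the Wall}\label{s:wall}

\begin{notation}\label{wallnot}
Let $S,\Gamma,\X,\T$ be as in Theorem \ref{main}, and let $s$ be a continuous equivariant section over $S^{\rm nf}$. Assume that $\sqrt{-1}\notin K$, so that $S/\Gamma$ is geometrically integral.

Choose a general real pencil of very ample curves on $S/\Gamma$, one of whose members has no real point. Its base points are reduced and nonreal, and their preimages lie outside $S^{\rm nf}$. No member is nonreduced or contains a branch curve. Blow up the preimages of the base points, and keep the name $S$. We obtain a $\Gamma$-invariant morphism $\pi:S\to\P^1$ with reduced fibers. The exceptional divisor $\Pi$ is $\pi$-ample, and $\Lambda$ permutes its complex components freely. The wall is $W=\pi^{-1}(\P^1(\R))\subset S(\C)$.

Let $k=\R(t)$. Let $k'$ be the field of germs along $\P^1(\R)$ of conjugation-equivariant meromorphic functions.
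\end{notation}

The following proposition is an equivariant form of Grauert's Oka principle \cite{Grauert}, combined with the uniformization of bundles on curves, cf.\ \cite{DS}.

\begin{prop}\label{wall}
For some conjugation-invariant neighborhood $\Omega$ of $\P^1(\R)$, there is a $\Lambda$-equivariant holomorphic section $x$ of $\T$ over $\pi^{-1}(\Omega)\setminus\Pi$ with the following properties.
\begin{enumerate}
\item It is algebraic over $k'$.
\item Over $W\cap S^{\rm nf}$ it is equivariantly homotopic to $s$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V\subset\P^1_\R$ be the complement of $t^2+1=0$. Over $V$, a large multiple of $\Pi/\Gamma$ has a section which is nowhere zero on $\Pi/\Gamma$, by relative ampleness. This gives a $\Gamma$-invariant real function $h$ with poles exactly along $\Pi$. The map
$$\varphi=(\pi,h):\pi^{-1}(V)\setminus\Pi\longrightarrow V\times\A^1$$
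is finite and flat. We use coordinates $(t,c)$ on the target. Put
$$\T^\natural=(\Res_\varphi\T)^\Gamma,\qquad \G^\natural=(\Res_\varphi\G)^\Gamma .$$
Weil restriction and passage to $\Gamma$-fixed points preserve smooth morphisms, cf.\ \cite{Edi}. So $\T^\natural$ and $\G^\natural$ are smooth over $V\times\A^1$, and the orbit maps are smooth.

\smallskip\noindent
\emph{A continuous section of $\T^\natural$.} Triangulate the pair $(W,W\cap S^{\rm nf})$ equivariantly. The cells outside $S^{\rm nf}$ are free and have dimension at most three. The fibers of $\T(\C)$ are $2$-connected, so $s$ extends equivariantly over $W$.

Let $\Xi\subset W$ be the set where $\varphi$ is not \'etale. It is compact, with finite fibers $\Xi_t$ over the circle. We modify $s$ so that it is holomorphic along the fibers of $\pi$ near $\Xi$. For each real $t$, linearize the actions of the stabilizers to find an equivariant holomorphic section $s_t$ near $\Xi_t$ which equals $s$ on $\Xi_t$. It is as close to $s$ as we wish near $\Xi_{t'}$, for $t'$ in a small interval around $t$. Cover the circle by finitely many such intervals.

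Pick a point $t'$ in the overlap of two consecutive intervals. Near $\Xi_{t'}$ the two sections satisfy $s_{t_2}=\exp(v)s_{t_1}$, with $v$ a small equivariant holomorphic section of $\Lie\G$. Pass from one to the other by $\exp(\chi(t)v)s_{t_1}$, where $\chi$ goes from $0$ to $1$ in a short interval around $t'$. The resulting section near $\Xi$ is $\exp(v')s$ with $v'$ small, continuous and equivariant. Cutting off $v'$ extends it to $W$.

The modified section can be restricted to the scheme-theoretic fibers of $\varphi$, and these restrictions vary continuously. They form a continuous conjugation-equivariant section of $\T^\natural$ over $\P^1(\R)\times\C$.

Choose small disjoint balls around the base points, permuted freely by $\Lambda$, over which $\G$ and $\T$ are holomorphically trivial. Fix $r$ so large that $W\cap\{|h|\ge r-2\}$ lies over these balls and misses $\Xi$. Let $\Delta=\{|c|\le r+3\}$. Approximate our section by an equivariant real-analytic section $s^\natural$ over $\P^1(\R)\times\Delta$. This is done by embedding in affine space, approximating by polynomials, averaging, and projecting to the nearest point of the fiber.

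\smallskip\noindent
\emph{A holomorphic section.} Let $\bar\partial$ refer to the variable $c$. The orbit maps are submersions, so $\bar\partial s^\natural=\xi\cdot s^\natural$ for an equivariant real-analytic $(0,1)$-form $\xi$ with values in $\Lie\G^\natural$. For $\tau\in[0,1]$ consider the linear equation
\begin{equation}\label{dbar}
\bar\partial u+[u,\tau\xi]=\xi .
\end{equation}
For fixed $(t,\tau)$ the left side is a Cauchy--Riemann operator $L$ on a disc with no boundary condition. It is therefore surjective from the Sobolev space $W^{3,2}$ onto $W^{2,2}$. After trivializing the bundle, its right inverse $L^*(LL^*)^{-1}$ depends real-analytically on $(t,\tau)$. Averaging over conjugation, we obtain an equivariant solution $u$ which is real-analytic in $(t,\tau)$.

Define $g_\tau$ by $g_0=1$ and $(\partial_\tau g_\tau)g_\tau^{-1}=u$. The form $A_\tau=(\bar\partial g_\tau)g_\tau^{-1}$ satisfies $\partial_\tau A_\tau=\bar\partial u+[u,A_\tau]$ and $A_0=0$. By \eqref{dbar}, so does $\tau\xi$. Hence $A_1=\xi$, and $x_1=g_1^{-1}s^\natural$ is holomorphic in $c$. It is also real-analytic in $t$. So it defines an equivariant holomorphic section of $\T$ over $\varphi^{-1}(\Omega\times\{|c|<r+2\})$, for a thin annulus $\Omega$.

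\smallskip\noindent
\emph{Meromorphic extension.} We work near one component of $\Pi$ from each $\Lambda$-orbit, and transport everything by $\Lambda$. There $\G$ and $\T$ are constant, with fibers $G$ and $G/P'$. Let $x_0\in G/P'$ be the base point. Fix a basis $e_1,\dots,e_d$ of $\Lie G$ consisting of nilpotent elements.

The region $r-2<|h|<r+2$ is Stein and has the homotopy type of a two-dimensional torus. By Grauert's theorem, $x_1=gx_0$ there, for a holomorphic map $g$ to $G$ which is homotopic to $1$ through holomorphic maps. Shrink $\Omega$ and restrict to $r-1<|h|<r+1$. Then $g$ is a finite product of maps close to $1$, hence a finite product of maps $\exp(fe_i)$ with $f$ holomorphic.

Vector bundles on $V\times\A^1$ are pulled back from $V$ \cite{Quillen}, so their sections have Laurent expansions in $c$. Apply this to $\varphi_*\O$ and truncate the expansions of the functions $f$. We obtain a map $\gamma$ to $G$, holomorphic on $r-1<|h|<\infty$ and meromorphic along $\Pi$, such that $\delta=g\gamma^{-1}$ is as close to $1$ as we wish.

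Let $B_{\rm in}$, $B_{\rm out}$ and $B_0$ be the Banach spaces of bounded equivariant holomorphic sections of $\Lie\G^\natural$ over $\Omega\times\{|c|<r+1\}$, over $\Omega\times\{|c|>r-1\}$, and over their intersection. Laurent expansion shows that $B_{\rm in}\oplus B_{\rm out}\to B_0$ is onto. Write $b\in B_{\rm out}$ as $\sum b_ie_i$ near the chosen components of $\Pi$, and put $\Phi(b)=\prod_i\exp(b_ie_i)$. This is meromorphic along $\Pi$ because the $e_i$ are nilpotent.

The map $(a,b)\mapsto\log(\exp(-a)\Phi(b))$ is a submersion at the origin. Thus, as in Cartan's lemma, $\delta=\exp(-a)\Phi(b)$ for some $a\in B_{\rm in}$ and $b\in B_{\rm out}$. The sections $\exp(a)x_1$ and $\Phi(b)\gamma x_0$ agree on the overlap, and they glue to the required section $x$.

A regular function on the quasi-affine scheme $\T^\natural$ pulls back under $x$ to an entire function of $c$ with polynomial growth. It is therefore a polynomial in $c$ with coefficients holomorphic in $t$. This proves (1). Over $|h|<r-2$ every modification above is an equivariant homotopy, which proves (2).
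\end{proof}

\section{Free Sections and Combs}\label{s:combs}

The next three sections are algebraic.

\begin{notation}\label{curve}
Let $C$ be a smooth projective geometrically connected curve over a field $k$. Let $\Sigma\subset C$ be a nonempty reduced divisor, and put $U=C\setminus\Sigma$. Let $\X\to U$ be a homogeneous fibration with generic fiber $X$, group scheme $G$ and cover $U'\to U$. Let $C'$ be the smooth completion of $U'$. Let $\T\to C$ be smooth and quasi-affine, and assume:
\begin{enumerate}
\item over $U$ it is a universal torsor for $\X$;
\item its geometric fibers over $\Sigma$ are irreducible and unirational.
\end{enumerate}
\end{notation}

For a divisor $E$ on $U'$, let $\T_E$ be the twist of $\T$ whose local sections are the rational sections $x$ such that $f\cdot x$ is a section of $\T$, where $f$ is a local equation of $E$. Over $\Sigma$ nothing changes. Let $M(E)$ be the scheme of sections of $\T_E$. Since $\X\to U$ is proper, every rational section of $\T$ which is regular at $\Sigma$ lies in a unique $M(E)$.

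Let $T_x$ be the pullback by $x$ of the relative tangent bundle of $\T_E$. We call $x$ \emph{$n$-free} if $H^1(T_x(-n\Sigma))=0$. Let $J_n$ be the scheme of sections of $\T$ over $n\Sigma$. It is an iterated affine bundle over $J_1$, so it is geometrically irreducible and unirational. The jet map $M(E)\to J_n$ is smooth at $n$-free sections.

\begin{lemma}\label{free}
Let $L/k$ be a field extension and $\Pi\subset U_L$ a nonempty finite set. If $M(E)(L)\ne\emptyset$, then for every $n$ there is an $n$-free section in $M(E')(L)$, for some divisor $E'$ on $U'_L$ with $E'-E$ supported over $\Pi$.
\end{lemma}

\begin{proof}
Let $x\in M(E)(L)$. Every simple factor of $G_{L(C)}$ is isotropic. The span of the nilpotent elements of its Lie algebra is an ideal, so there is a basis $e_1,\dots,e_d$ of nilpotent elements. For a sufficiently small nonzero ideal $I\subset\O(C_L\setminus\Pi)$, the formula
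$$x_f=\prod_i\exp(f_ie_i)\cdot x,\qquad f\in I^d,$$
defines sections of $\T_E$ outside $\Pi$.

Fix a general closed point $c$ and an integer $\ell>h^0(\omega_C(n\Sigma))$. Let the $f_i$ range over a finite-dimensional subspace of $I$ which surjects onto $\O/\mathfrak m_c^\ell$. The map from $f$ to the restriction of $x_f$ to $\ell c$ is smooth at $f=0$. On a dense open set of parameters this map is smooth and the $x_f$ form a family in a single $M(E')$. Take an $L$-point $f$ of this set.

Then $H^0(T_{x_f})$ surjects onto $T_{x_f}|_{\ell c}$. The image of a nonzero map $T_{x_f}\to\omega_C(n\Sigma)$ would thus have at least $\ell$ independent sections. So there is no such map, and we conclude by Serre duality.
\end{proof}

\begin{remark}\label{freerem}
The proof uses only two properties. The generic fiber is homogeneous under a semisimple group with isotropic factors. Over $U$ the family is a torsor under $\Res_{U'/U}\mathbb G_m$ over a smooth projective family, where $U'$ may be empty.
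\end{remark}

Let $2\rho^\vee$ be the sum of the positive coroots. The principal $\SL_2\to G$ gives a \emph{principal curve} $\P^1\to G/B$ of class $2\rho^\vee$. Let $\beta$ be the image of $4\rho^\vee$ in $H_2(G/P)$. Its coordinates are positive and invariant under monodromy. For a divisor $H$ on $U$, we write $\beta H$ for its pullback to $U'$ weighted by these coordinates.

\begin{construction}\label{comb}
Let $H\subset U$ be a reduced divisor. Blow up $C\times\A^1$ along $H\times\{0\}$. Pull back $\T_E$, and twist it by $\beta$ times the strict transform of $H\times\A^1$. Let $\M_H\to\A^1$ be the relative scheme of sections.

Over $\mathbb G_m$ this scheme is $M(E+\beta H)\times\mathbb G_m$. A point over $0$ is a \emph{comb}. It consists of a \emph{handle} $x\in M(E)$ and, for each $q\in H$, a \emph{tooth}, which is a map $\P^1\to\X_q$ of class $\beta$ based at the image of $x(q)$. The combs with a given handle form a nonempty smooth geometrically irreducible variety.

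The tangent bundle of $\T$ is globally generated along the teeth. So a comb with $n$-free handle is a smooth point of $\M_H\to\A^1\times J_n$.
\end{construction}

\section{Connecting the Components}\label{s:connect}

The idea that components of the space of sections merge after one attaches enough rational curves comes from \cite{dJHS,Zhu}. We need a version with fixed jets and a fixed divisor of poles.

\begin{prop}\label{connect}
There are an integer $c_0$ and dense open subsets of the geometric fibers of $\T$ over $\Sigma$ with the following property. Let $m\ge c_0$ and $n=m+2c_0$. Let $x,x'\in M(E)$ be $n$-free sections, defined over an algebraically closed field, which pass through these open subsets and have the same $n$-jet. If $\deg H$ is large enough, then the combs with handles $x$ and $x'$ lie in a single irreducible component of a fiber of $\M_H\to J_m$.
\end{prop}

\begin{proof}
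Over $\overline k(C)$ the group $G$ is quasisplit \cite{Ste}. Hence $X$ contains a big cell $\A^d$, over which $\T$ is $\A^d\times Q$. Write $x=(u,q)$ in these coordinates, where $q$ is a rational function on $C'$. Let $\mathfrak B_\ell(x)$ be the following condition on $(u_1,q_1)$:
$$u_1-u\equiv0,\qquad q_1/q\equiv1\pmod{\ell\Sigma}.$$

Delete suitable proper closed subsets of the fibers over $\Sigma$. Then the change of coordinates between this chart and the model $\T$, and its inverse, have poles only along these fibers, of fixed orders. So there is a $c_0$ such that, with $\ell=m+c_0$, having the same $n$-jet as $x$ implies $\mathfrak B_\ell(x)$, and $\mathfrak B_\ell(x)$ implies having the same $m$-jet as $x$. The same holds for infinitesimal deformations. In particular, the deformations of $x$ and of $x'$ subject to $\mathfrak B_\ell(x)$ are governed by bundles with vanishing $H^1$.

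Extend $\X$ to $\X^\flat\to C$ by gluing in the affine space bundle $u+\O(-\ell\Sigma)^d$ near $\Sigma$. Extend the universal torsor by using $q$ as a trivialization. Consider stable maps to $\X^\flat$ of genus $g(C)$ and of degree one over $C$. Such a map consists of a section, its \emph{main component}, and of trees of rational curves in fibers. No tree lies over $\Sigma$, because the fibers there are affine. The classes of the trees define an effective divisor on $U'$.

We have the Abel map $a$ from the stack of these maps to the generalized Picard scheme $\Pic(C',\ell\Sigma)$. It is defined by pulling back the fundamental line bundle and taking the determinant of cohomology, as in \cite[\S3]{Zhu}. The trivialization over $\ell\Sigma$ is carried along. Attaching trees with divisor $B$ adds $[B]$ to the value of $a$. Let $\mathfrak F$ be the fiber of $a$ over $a(u)+[\beta H]$. The sections in $\mathfrak F$ are exactly the points of $M(E+\beta H)$ which satisfy $\mathfrak B_\ell(x)$.

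On a curve as above, a $Q$-torsor is determined by its determinant and its degrees on the rational components. So, locally over the smooth stack of such curves, $\mathfrak F$ is a space of sections of a twist of the universal torsor, subject to $\mathfrak B_\ell(x)$. The tangent bundle is globally generated on the trees. Hence $\mathfrak F$ is smooth, and the nodes can be smoothed, at every point whose main component is $u$ or the image $u'$ of $x'$.

The locus of $\mathfrak F$ with main component $u$ is connected. Indeed, it maps properly onto the set of effective divisors on $U'$ which are equivalent to $\beta H$ with modulus $\ell\Sigma$. That set is an affine space. The fibers are products of spaces of genus zero stable maps through given points, so they are connected. The same applies to $u'$.

It remains to join these two loci. The sections $(1-\lambda)u+\lambda u'$ stay in $\X^\flat$ near $\Sigma$ for all $\lambda\in\A^1$. After a finite base change they extend to a family of stable maps $f_\lambda$ over a smooth irreducible curve. This family has members with main components $u$ and $u'$.

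If $\deg H$ is large, then by Riemann--Roch the pairs $(\lambda,B)$ with $B$ effective on $U'$ and
$$a(f_\lambda)+[B]=a(u)+[\beta H]$$
form an affine space bundle over the parameter curve. For each $\lambda$, a general such $B$ has reduced image in $C$ and avoids the trees of $f_\lambda$. Attach to $f_\lambda$ a line of the corresponding class at each point of $B$, in all possible ways. This gives an irreducible family in $\mathfrak F$ which meets both loci.

Hence both loci lie in the smooth part of a single irreducible component of $\mathfrak F$. The combs with handles $x$ and $x'$ can be smoothed in $\M_H$ subject to $\mathfrak B_\ell(x)$. Their smoothings are $m$-free and belong to one irreducible family of sections with constant $m$-jet. The proposition follows.
\end{proof}

\section{Linear Families and Their Brackets}\label{s:bracket}

In this section we extend scalars to an uncountable algebraically closed field. For the maximal rationally connected (MRC) fibration of a variety, taken on a smooth compactification, see \cite[IV.5]{Kollar}. It contracts every rational curve through a very general point, and its base is not uniruled \cite{GHS}.

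\begin{prop}\label{bracket}
There is an integer $m$, depending only on $\T$, with the following property. Let $Z_0$ be an irreducible component of the $1$-free locus of $M(E)$. Let $H$ have large degree and avoid a certain finite subset of $U$. Let $Z\subset M(E+\beta H)$ be the component obtained by smoothing combs with handle in $Z_0$. Then the MRC fibration of $Z$ contracts the components of a general fiber of $Z\to J_m$.
\end{prop}

\subsection{Two auxiliary fibrations}

Choose a Borel subgroup $B\subset G$ over $U$, with unipotent radical $B_u$. Then $\T|_U$ is the twist of $G/P'$ by a divisor, for a parabolic subgroup $P\supset B$. Let $Y$ be the twist of $G/B_u$ by the same divisor. It is a universal torsor for the full flag fibration, and it maps to $\T$. All the constructions below are equivariant for the torus $B/B_u$, so they pass to twists. Tangent bundles are taken relative to $C$.

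The tangent bundle of $Y$ is associated with $\g/\mathfrak b_u$. Let $D_j\subset T_Y$ be the subbundle spanned by the Cartan subalgebra and the negative root spaces of height at most $j$. For $j\ge1$ the Lie bracket of vector fields induces a surjection of vector bundles
$$b_j:D_1\otimes D_j\longrightarrow D_{j+1}/D_j .$$
Let $R_j$ be its kernel.

We call a subbundle of a tangent bundle \emph{linear} if it is the relative tangent bundle for a presentation of the space as an open subset of a vector bundle. Given a section, we can add to it sections of a linear subbundle. This produces a family of sections parametrized by an open subset of an affine space.

Let $o$ be a monodromy orbit of simple roots, and $P_o$ the corresponding parabolic subgroup. Let $T_o$ be the relative tangent bundle of $Y$ over the twist of $G/P_o'$. The sum of the $T_o$ is direct and contains $D_1$. There are two kinds of orbits.

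In the first kind no two roots are adjacent. The fibers are products of copies of $\A^2\setminus\{0\}$, so $T_o$ is linear.

In the second kind the orbit is a union of diagrams of type $A_2$. The fibers are products of copies of
$$\{(v,w)\in\A^3\times(\A^3)^\vee: v\ne0,\ w\ne0,\ \langle v,w\rangle=0\}.$$
This is an open subset of the null cone of a quadratic form of rank $6$. Let $P_*$ be the parabolic subgroup attached to the union of the orbits of the second kind. Let $Y^+\to Y$ parametrize, for each such factor, an isotropic plane containing $(v,w)$. Its fibers are products of quadric surfaces. If there is no orbit of the second kind, then $Y^+=Y$.

Up to twist, the fibers of $Y^+\to G/P_*'$ are open in products of copies of the quotient of $\Spin_6$ by a maximal unipotent subgroup and a torus of rank two. So the height filtration of $\Spin_6$ gives a filtration $D_j^+$ of the relative tangent bundle of this map. We have surjective brackets $b_j^+$ as above, with kernels $R_j^+$. Moreover
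$$D_1^+=I\oplus T_{Y^+/Y},$$
where $I$ is the linear subbundle which moves $(v,w)$ inside the chosen plane.

\begin{lemma}\label{teeth}
Through a general point of $Y^+/(B/B_u)$ there is a vertical rational curve, lying over a curve of class $4\rho^\vee$ in $G/B$, on which the bundles
\begin{equation}\label{list}
D_j,\quad R_j,\quad D_j^+,\quad R_j^+\quad(j\ge1),\qquad T_{Y/\T},\qquad T_{Y^+/Y}
\end{equation}
are ample or zero.
\end{lemma}

\begin{proof}
We work in one fiber, and first compute on the principal curve in $G/B$. The principal nilpotent element maps $\g_{-\alpha}$ onto the line of $\alpha^\vee$, for each simple root $\alpha$. These two lines therefore give a subbundle $\O(1)^2$, and $D_1$ is the sum of these subbundles. For $j\ge1$, the quotient $D_j/D_{j-1}$ is a sum of copies of $\O(2j)$. Hence every $D_j$ with $j\ge1$ is ample. The same argument with the roots of the Levi subgroup of $P$ applies to $T_{Y/\T}$.

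The bundle $R_j$ contains the ample subbundle $D_0\otimes D_j+D_1\otimes D_{j-1}$. The quotient is a sum of copies of $\O(2j+2)$. So $R_j$ is ample.

Now compose the principal curve with a double cover of $\P^1$, and fix its image in the twist of $G/P_*'$. The principal nilpotent element is regular in each factor $\SL_3$. So each quadratic bundle of rank $6$ along this curve is a constant quadratic space tensored with $\O(4)$. The lifts of the fixed curve to $Y$ thus form an open subset of a product of spaces of degree four maps from $\P^1$ to the null cone. This set is irreducible. On a nonempty open subset of it, $D_j$, $R_j$ and $T_{Y/\T}$ are ample.

The principal curve of $\Spin_6$ lies over a curve of degree four in the quadric. On it, $D_j^+$, $R_j^+$ and $T_{Y^+/Y}$ are quotients of bundles which we have just shown to be ample. Since $T_{Y^+/Y}$ is ample, nearby curves of degree four lift to curves with the same properties. This gives a second nonempty open subset.

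A curve in both open subsets has all the required properties. The full tangent bundle is ample on it, so its deformations pass through a general point.
\end{proof}

\subsection{Proof of Proposition \ref{bracket}}

The fibrations $Y\to\T$ and $Y^+\to Y$ are birationally products with affine spaces. For the first this follows from the Bruhat decomposition, and for the second from Tsen's theorem and homogeneity. So they extend to smooth morphisms of quasi-projective models $\Y^+\to\Y\to\T$ over $C$, with nonempty fibers over $\Sigma$.

Extend our subbundles by saturation. Shrink the fibers over $\Sigma$ so that these sheaves, their quotients and the images of the brackets are locally free. After shrinking further, there is an integer $c\ge1$ with the following properties.
\begin{enumerate}
\item The cokernels of $b_j$ and $b_j^+$ are killed by $\O(-c\Sigma)$.
\item We have $D_1(-c\Sigma)\subset\bigoplus_oT_o$ and $D_1^+(-c\Sigma)\subset I\oplus T_{\Y^+/\Y}$.
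\item If we add to a section of a model a section of one of our linear subbundles which vanishes on $c\Sigma$, the result stays in the model near $\Sigma$.
\end{enumerate}
Every multiple of $\Sigma$ used below is bounded in terms of $c$ and the root system. Fix a divisor $A$ which exceeds all of them by $(2g(C)+2)\Sigma$.

\smallskip\noindent
\emph{Vanishing.} A general section in $Z_0$ has general values over $\Sigma$. By weak approximation on rational varieties, it lifts to a twist of $\Y$, and this lift lifts in turn to $\Y^+$. Applying Remark \ref{freerem} at each of the two stages, we may assume that the lifts are $1$-free relative to the previous stage. Deform the resulting section to a general one, $\sigma_0$. At all but finitely many points of $U$ we can attach to $\sigma_0$ a curve as in Lemma \ref{teeth}. Do so at the points of $H$.

On this comb the three successive relative tangent bundles have vanishing $H^1$. So it can be smoothed over the blown-up surface of Construction \ref{comb}. We obtain components $Z^+$ and $\widetilde Z$ of the spaces of sections of twists of $\Y^+$ and $\Y$, with dominant maps
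$$Z^+\longrightarrow\widetilde Z\longrightarrow Z .$$

Let $N$ be a bundle in \eqref{list}. As in \cite[II.7.10]{Kollar}, twist $N(-A)$ by the exceptional divisor of the blown-up surface. On the handle we get $\sigma_0^*N(H-A)$, and on each tooth we get a globally generated bundle. So $H^1$ vanishes on the comb when $\deg H$ is large. By semicontinuity,
\begin{equation}\label{vanish}
H^1(C,\sigma^*N(-A))=0
\end{equation}
for a general section $\sigma$. In particular, every quotient bundle of $\sigma^*N(-n\Sigma)$ has slope greater than $2g(C)$, for all the integers $n$ that we use. By Butler's theorem \cite{Butler}, for two bundles $N_1,N_2$ with this slope property the map $H^0(N_1)\otimes H^0(N_2)\to H^0(N_1\otimes N_2)$ is surjective.

\smallskip\noindent
\emph{Brackets.} From now on we work near a very general $\sigma$ and omit $\sigma^*$. On each of $Z^+$, $\widetilde Z$ and $Z$, let $\F$ be the kernel of the differential of the map to the MRC quotient of $Z$. It is closed under the Lie bracket. By (3) it contains $H^0(N(-c\Sigma))$ for each of our linear subbundles $N$, since these directions are tangent to rational families.

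We claim that, on $\widetilde Z$,
\begin{equation}\label{step}
H^0(D_j(-n\Sigma))\subset\F\quad\Longrightarrow\quad H^0(D_{j+1}(-(2n+c)\Sigma))\subset\F ,
\end{equation}
and that the same holds for the $D_j^+$ on $Z^+$.

Let $\xi$ and $\eta$ be local vector fields on $\widetilde Z$ with values in $H^0(D_1(-n\Sigma))$ and $H^0(D_j(-n\Sigma))$. Their bracket lies in $\F$. It vanishes on $n\Sigma$, because both fields are tangent to the fibers of the $n$-jet map. Let $\theta$ be a local $1$-form on a fiber of $Y$ which annihilates $D_j$, and pull it back by evaluation. Then $\theta([\xi,\eta])=-d\theta(\xi,\eta)$. Hence $[\xi,\eta]$ is a section of $D_{j+1}(-n\Sigma)$, and its class modulo $D_j$ is $b_j(\xi\otimes\eta)$.

By Butler's theorem and \eqref{vanish} for $R_j$, these classes span the sections of $\operatorname{im}(b_j)(-2n\Sigma)$. By (1), every section of $D_{j+1}(-(2n+c)\Sigma)$ is therefore a sum of brackets and a section of $D_j(-n\Sigma)$. This proves \eqref{step}. The proof on $Z^+$ is identical.

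\smallskip\noindent
\emph{Conclusion.} On $Z^+$, the distribution $\F$ contains $H^0(T_{\Y^+/\Y})$ by definition, and it contains $H^0(I(-c\Sigma))$. By (2) it contains $H^0(D_1^+(-2c\Sigma))$. Iterate \eqref{step} and project to $\widetilde Z$, using \eqref{vanish} for $T_{\Y^+/\Y}$. We find an integer $m'\ge c$ such that $H^0(T_o(-m'\Sigma))\subset\F$ for all orbits $o$ of the second kind. For orbits of the first kind this holds by linearity.

By (2), $H^0(D_1(-(m'+c)\Sigma))\subset\F$ on $\widetilde Z$. Iterate \eqref{step} again and project to $Z$, using \eqref{vanish} for $T_{\Y/\T}$. We get an integer $m$, depending only on $c$ and the root system, such that $\F$ contains $H^0(T_x(-m\Sigma))$ at a very general $x\in Z$. This is the tangent space to the fiber of $Z\to J_m$. \qed

\section{Proofs of the Main Theorems}\label{s:proof}

We first combine the last two sections. The integer $m$ of Proposition \ref{bracket} may be increased, so we take $m\ge c_0$ and $m\ge1$, and put $n=m+2c_0$.

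\begin{theorem}\label{hull}
In Notation \ref{curve}, let $E$ be defined over $k$, and let $Z_0$ be an irreducible component over $k$ of the $n$-free locus of $M(E)$. Let $H$ be a reduced divisor over $k$ which has large degree and avoids a certain finite set. Then the combs with handle in $Z_0$ lie in a smooth open subvariety $Z_H\subset\M_H$ which is geometrically integral and geometrically rationally connected.
\end{theorem}

\begin{proof}
These combs form an irreducible $k$-scheme inside the smooth locus of $\M_H\to\A^1\times J_m$. Let $Z_H$ be the component of that locus which contains them.

Let $j$ be a geometric generic point of $J_m$. The fiber of $Z_0$ over $j$ has finitely many components. Each of them dominates the irreducible fiber of $J_n\to J_m$, so any two contain sections with the same $n$-jet. By Proposition \ref{connect}, all our combs over $j$ lie in one component of the fiber of $Z_H$ over $j$.

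The Galois group of $k(J_m)$ permutes the components of this smooth fiber transitively, and it preserves the set of combs. So the fiber is irreducible. Since $J_m$ is geometrically irreducible, so is $Z_H$.

Now $Z_H$ is birational to $Z\times\mathbb G_m$, with $Z$ as in Proposition \ref{bracket}, and the general fiber of $Z\to J_m$ is irreducible. So the MRC fibration of $Z$ factors through $J_m$. As $J_m$ is geometrically unirational, the MRC quotient is a point.
\end{proof}

\begin{theorem}[Wu {\cite[Theorem 1]{Wu}}]\label{wu}
Let $B$ be a smooth projective connected curve over $\R$. Let $\mathcal Z\to B$ be proper and flat, with $\mathcal Z$ regular and with smooth, geometrically rationally connected generic fiber. Let $u$ be an equivariant holomorphic section over a conjugation-invariant neighborhood of $B(\R)$. Then $u$ is a limit, uniformly on compact sets, of algebraic sections defined over $\R$.
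\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
A $K$-point of $X$ is an equivariant rational section. It becomes a morphism on a smooth equivariant blowup, where it defines a $\Gamma$-stable parabolic subgroup $P\subset\G$. Then $\G/P'$ is an equivariant universal torsor with an equivariant algebraic section. This proves necessity.

Conversely, suppose that $\T$ and the continuous section $s$ are given. If $\sqrt{-1}\in K$, then $X(K)\ne\emptyset$ by \cite{Zhu}. Otherwise we use Notation \ref{wallnot}. Let $\widetilde C$ be the generic fiber of $\pi$ and put $C=\widetilde C/\Gamma$, so that $K=k(C)$. Let $\Sigma\subset C$ be a nonempty finite set which contains the branch points and misses the image of $\Pi$.

The scheme $(\Res_{\widetilde C/C}\T)^\Gamma$ is smooth and quasi-affine over $C$. Outside $\Sigma$ it is a universal torsor for a homogeneous fibration with generic fiber $X$. The smooth affine group scheme $(\Res_{\widetilde C/C}\G)^\Gamma$ acts on it with smooth orbit maps. So each component of each geometric fiber is homogeneous under a connected linear group, and hence unirational.

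Consider a branch point. It lies under a curve $D\subset S$ with inertia group $\Gamma_D\ne1$. The geometric fiber over the branch point is an iterated affine bundle over the $\Gamma_D$-fixed locus in a fiber of $\T|_D$. Since $D(\C)\subset S^{\rm nf}$, the section $s$ selects a component of this fixed locus at every point of $D(\C)$, continuously and equivariantly. The selected component is invariant under monodromy, under the stabilizer of $D$ and under conjugation. It is therefore defined over the residue field of the branch point. Delete all the other components. We obtain a model over $C$ as in Notation \ref{curve}.

Proposition \ref{wall} gives a section over $k'$ outside $\Pi$. By part (2) of that proposition it passes through the selected components. By Lemma \ref{free} we get an $n$-free section $x\in M(E)(k')$, where $E$ is supported over $\Pi$. The exceptional curves map to nonreal points with trivial stabilizer, so the points of $C'$ over $\Pi$ have residue field $\C(t)$. They remain irreducible over the formally real field $k'$. Thus \emph{$E$ is defined over $k$}.

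Let $Z_0$ be the component containing the image of $x$. Apply Theorem \ref{hull} with a divisor $H$ all of whose residue fields contain $\C(t)$. Such divisors are cut out by curves in $S/\Gamma$ which are not geometrically irreducible.

Over these residue fields $G$ is quasisplit \cite{Ste}, so the principal curve is defined, and there is a rational curve of class $\beta$. Over any extension field, the rational points of $G$ act transitively on those of $G/P$ \cite{BT}. So we can attach teeth to $x$ along $H$ over $k'$. Hence $Z_H(k')\ne\emptyset$.

Choose a smooth projective compactification of $Z_H$, and a regular projective model of it over $\P^1_\R$. By properness, the $k'$-point is an equivariant holomorphic section near $\P^1(\R)$. It is not contained in the closure of the complement of $Z_H$. Theorem \ref{wu} therefore gives a $k$-point of $Z_H$. This point is a section or a comb. The section, or the handle of the comb, gives a $K$-point of $X$.
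\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
A rational section is defined outside a finite subset of $S$. There it gives a universal torsor with a section, as above. This torsor extends to $\X$, because line bundles on the smooth variety $\X\times_SS'$ extend across codimension two.

Conversely, let $s$ be a continuous section of $\T(\R)$ outside a finite set. We extend it across a point $b$ of this set, after blowing up real points near $b$ and twisting $\T$ by exceptional divisors. Theorem \ref{main} with $\Gamma=1$ then applies.

Trivialize $\T(\R)\to\X(\R)$ over a small disc around $b$. On the boundary, $s$ is a loop in $\T_b(\R)$. Let $\ell$ be its image in $\X_b(\R)$. The real Bruhat cells of $\X_b(\R)$ are algebraic, so its mod $2$ homology is generated by algebraic cycles \cite{BH}. In particular $H^1(\X_b(\R),\Z/2)$ is generated by the classes $w_1$ of real line bundles. These bundles become trivial on $\T_b$. Hence $\ell$ is zero in mod $2$ homology, and so it is a product of squares in the fundamental group.

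Consequently the section of $\X(\R)$ extends over a nonorientable surface $N$, obtained by blowing up finitely many points of the disc. The pullback of $\T(\R)$ to $N$ is a torsor under a product of copies of $\R^*$ and $\C^*$, one for each point of $S'$ over $b$. It is trivialized on $\partial N$. The obstructions to extending the trivialization lie in copies of $H^1(N,\partial N;\Z/2)$ and of $H^2(N,\partial N;\Z)=\Z/2$.

The first group is generated by the classes $w_1(\O(e))$ of the exceptional curves $e$. The second is generated by $c_1(\O(e)\otimes\C)$, whose reduction mod $2$ is $w_1(\O(e))^2\neq0$. So twisting $\T$ by a divisor on $S'$ lying over the exceptional curves kills all the obstructions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quadric}]
The universal torsors of the quadric bundle are the cones of nonzero isotropic vectors in $V\otimes N$, for $N\in\Pic(S)$. At a real point of signature $(a,b)$ with $a,b\ge1$, the real fiber is $S^{a-1}\times S^{b-1}\times\R_{>0}$. It is connected outside $\Theta$. Over $\Theta$ its components form the double cover with class $w+w_1(N)$. A fiber bundle over a compact surface has a section outside a finite set exactly when its covering of components has a section. Now apply Theorem \ref{smooth}.
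\end{proof}

\begin{proof}[Proof of Corollary \ref{quasisplit}]
The condition is necessary by \cite{CTS}. If it holds, the generic fiber has a universal torsor, and this torsor extends to $\X$ because line bundles do. By Theorem \ref{smooth}, it suffices to show that $\T_b(\R)$ is nonempty and connected for every real $b$.

The space $\X_b(\R)$ is nonempty and connected. Since the group is quasisplit, each real fundamental line bundle is dual to a real Schubert line. Going around this line changes the sign of the corresponding factor $\R^*$ of $Q_b(\R)$, and of no other factor. Hence $\T_b(\R)$ is connected.
\end{proof}

\end{document}
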